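# Stabilization in the braid groups: one template is enough

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fix a positive integer $m$. We prove that two closed braids with at most $m$ strands which represent the same oriented link type are related either by exchange moves and destabilizations, or by exchange moves and a *single* move from a finite list of templates. The list depends only on $m$, and neither braid need have minimal braid index. This strengthens the Markov theorem without stabilization of Birman and Menasco. We also prove that, up to exchange moves, the number of closed $m$-braid representatives of a link type is bounded in terms of $m$ alone. There is an application to transverse links.

## 1 Introduction

### 1.1 The problem

A *braid structure* $\mathbf H$ on an oriented link $L\subset S^3$ is a fibration of the complement of an unknot $\mathbf A$, the *axis*, by discs $H_\theta$ to which $L$ is positively transverse. We call these discs *pages*. The link together with the structure is a *closed braid* $X$, and its *braid index* $b(X)$ is the number of points of $L$ in a page. The least braid index in a link type $\mathcal X$ is written $b(\mathcal X)$.

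An *exchange move* replaces the closure of $P\sigma_{n-1}Q\sigma_{n-1}^{-1}$ by that of $P\sigma_{n-1}^{-1}Q\sigma_{n-1}$, where $P,Q\in B_{n-1}$. Closed braids related by exchange moves and braid isotopy are *exchange equivalent*. Markov's theorem joins any two representatives of $\mathcal X$, but it allows the braid index to rise along the way. The following is known when this is forbidden.

1. Exchange moves turn a closed braid representing a split link into a split braid [BM4]. Together with destabilizations, they simplify every representative of an unlink [BM5].
2. A link type of braid index 3 has at most two conjugacy classes of 3-braid representatives, and one flype relates them [BM3].
3. A link type has finitely many closed $m$-braid representatives up to exchange equivalence [BM6]. Ito [It] made the argument quantitative. The resulting bounds grow with the genus of the link.
4. The Markov theorem without stabilization (MTWS) of Birman and Menasco [BM] provides a finite set of templates for each $m$. An $m$-braid representative can be carried to any representative of minimal braid index by exchange moves, destabilizations and template moves, none of which raises the braid index. The number of template moves is not bounded in terms of $m$.

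Later, Dynnikov and Prasolov [DP1, DP2] showed that the two kinds of stabilization can be performed independently; see also LaFountain and Menasco [LM]. Their results do not bound the number of template moves or of exchange classes either.

Our aim is to show that the picture in (2), with boundedly many classes and one move between any two, holds at every braid index.

### 1.2 Block-strand diagrams and templates

We recall the language of [BM]. A *block* is a ball $D^2\times I$ whose discs $D^2\times\{t\}$ lie in pages. A *block-strand diagram* $\mathcal D$ consists of disjoint blocks and of strands positively transverse to the pages. At each block, some number $k\ge2$ of strands enter one end and $k$ leave the other. A *braiding assignment* $\beta$ puts a $k$-braid in each such block, producing a closed braid $\mathcal D(\beta)$.

A *template* is a pair $(\mathcal D_+,\mathcal D_-)$ of diagrams with an ambient isotopy from one to the other which respects the identifications of the blocks with standard blocks. It defines the moves $\mathcal D_+(\beta)\to\mathcal D_-(\beta)$.

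A block is *full* if its $k$ equals the braid index of the diagram. Full blocks are excluded in [BM], except after a destabilization. We allow them unless we say otherwise.

### 1.3 Statement of results

**Theorem 1 (MTWS with one template).** *For each $m$ there is a finite set $\mathcal T(m)$ of templates without full blocks which has the following property. Let $X_+,X_-$ be any closed braids of the same oriented link type, with $m=b(X_+)\ge b(X_-)$. Then at least one of the following holds.*

1. *Exchange moves and destabilizations carry $X_+$ to $X_-$.*
2. *There are $(\mathcal D_+,\mathcal D_-)\in\mathcal T(m)$ and a braiding assignment $\beta$ such that $X_+$ is exchange equivalent to $\mathcal D_+(\beta)$ and $X_-$ is exchange equivalent to $\mathcal D_-(\beta)$.*

In fact one choice of blocks, with one braiding assignment, serves for all representatives at once.

**Theorem 2.** *For each $m$ there are finitely many finite families of block-strand diagrams of braid index at most $m$, with the following properties.*

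1. *Any two diagrams in the same family form a template.*
2. *For every link type $\mathcal X$ with $b(\mathcal X)\le m$ there are a family $\{\mathcal D_1,\dots,\mathcal D_r\}$ and a single braiding assignment $\beta$ such that each representative of $\mathcal X$ with at most $m$ strands is exchange equivalent to one of $\mathcal D_1(\beta),\dots,\mathcal D_r(\beta)$.*

**Corollary 3 (Uniform finiteness).** *There is a number $\nu(m)$ such that every oriented link type has at most $\nu(m)$ closed braid representatives with at most $m$ strands, up to exchange equivalence.*

**Corollary 4.** *In the standard contact 3-sphere, $\mathcal X$ has at most $\nu(b(\mathcal X)+d)$ transverse isotopy classes whose self-linking number is $2d$ less than the maximum.*

**Remark 1.1.** Theorem 1 gives a sequence of moves of the kind provided by the MTWS, with at most one template move and with no minimality hypothesis. It makes no use of the complexity function of [BM], and no assertion about it. Our proof is by compactness, so it neither lists $\mathcal T(m)$ nor gives an upper bound for $\nu(m)$. ◇

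**Remark 1.2.** The one template move cannot be omitted. Infinitely many knot types have two closed 3-braid representatives with the same self-linking number which are not transversally isotopic [BM2], and exchange moves preserve transverse type [BW]. Split unions of $r$ distinct such knots show that $\nu(3r)\ge2^r$. ◇

### 1.4 Plan of the paper

We hold the link fixed and vary its braid structure. In Section 2 blocks become marked discs. Section 3 shows, by braid foliations, that a fixed marked link has finitely many braid structures of bounded index up to exchange moves. It also shows that a suitable disc can be moved into a page as soon as its boundary can.

Sections 4 and 5 study an infinite sequence of closed braids of bounded index. Its unbounded part is concentrated on finitely many subsurfaces of pages. We show that the boundary curve enclosing the most strands can be recognized from the geometry of the link complement. It therefore lies in a page of *every* braid structure of bounded index. In Section 6 we add the resulting discs one at a time and prove the theorems. Section 7 lists open problems.

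**Conventions.** The integer $m$ is fixed. All homeomorphisms of $S^3$ preserve orientation. A set is *level* if it lies in the interior of a page. We write $\lambda(c)$ for the linking number of a curve $c$ with $L$. We use geometrization, and the characteristic submanifold and torus (JSJ) decomposition of [JS, Jo].

## 2 Getting started

### 2.1 Marked links

A *coherent disc* is an embedded oriented disc which meets $L$ transversally, in its interior, and always positively. A *marked link* $\Lambda$ is an oriented link $L$ with finitely many disjoint coherent discs, the *marks*. Each mark meets $L$ in some number $k\geq2$ of points and is parametrized by a standard disc with $k$ points. We call $\Lambda$ *non-split* if no sphere separates the union of $L$ and the marks.

A *braid structure on $\Lambda$* is a braid structure on $L$ in which the marks are level. We may assume that they lie in distinct pages. Thickening them gives a block-strand diagram. Every homeomorphism of $S^3$ is isotopic to the identity, so two braid structures on the same marked link give a template.

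Given a braid for each mark, cut along a parallel copy of the mark and reglue by that braid. Call the result $\Lambda(\beta)$. Each braid structure on $\Lambda$ is inherited by $\Lambda(\beta)$, and the effect on the closed braid is to insert $\beta$.

Two braid structures on $\Lambda$ are *equivalent* if, for every $\beta$, the two resulting closed braids are exchange equivalent. Equivalence survives the insertion of braids and the erasure of marks. We often describe a change of structure by moving $\Lambda$ instead.

### 2.2 Interchanges

The following move is the braid analogue of the generalized exchange move of [Dy]. Suppose that the circle of angles is covered by intervals $I_1,I_2$ which overlap at their ends. Let $\alpha_1,\alpha_2$ be adjacent arcs of $\mathbf A$. Suppose that for $\theta\in I_j$ the arc $\alpha_j$ is cut off from the rest of $H_\theta$ by a continuously varying arc which misses $L$ and the marks.

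Shrink the region so cut off, with its contents, into a small ball about a point of $\alpha_j$. Whatever leaves the $j$th ball does so at angles outside $I_j$, and these two sets of angles are disjoint. So the balls can be slid past each other along the axis. We call this an *interchange*. A surface which also misses the cutting arcs is carried along, and its foliation by pages is unchanged.

**Lemma 2.1.** *An interchange produces an equivalent braid structure.*

*Proof.* Insert any braids at the marks. Postpone the braiding inside the $j$th region until the end of $I_j$. Each strand in that region may then be kept close to its own small subarc of $\alpha_j$. The interchange becomes a product of interchanges of adjacent small subarcs, each carrying one strand. Each of these reverses the two crossings at which the two strands pass each other next to the axis, and so is an exchange move. ∎

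## 3 Braid foliations in the presence of marks

### 3.1 Tiled surfaces

Fix a braid structure on $\Lambda$. We consider oriented surfaces $F$ of two kinds:

* a Seifert surface without closed components which is *adapted*, meaning that it meets each mark transversally, in one arc from each point of $L$ to the boundary of the mark;
* a sphere which misses the marks and is transverse to $L$.

The points of $F\cap\mathbf A$ are *vertices*, and are signed as usual. We call $F$ *tiled* if it is radially foliated near the vertices, all but finitely many pages meet it transversally in arcs, and each exceptional page contains one *event* and no mark. An event is either a *saddle* or a *passage*. In a passage, a leaf jumps across a level disc of $F$ which contains points of $L$. We require that every point where $L$ pierces $F$ lie in a passage. An event is positive if the normal to $F$ there points towards increasing $\theta$.

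Regular leaves are *$a$-arcs*, from a positive vertex to $L$, or *$b$-arcs*, between vertices of opposite sign. Saddles have types $aa$, $ab$ and $bb$.

Any $F$ can be tiled by an isotopy. Indeed, centers and closed leaves are removed by finger moves along arcs in pages [IK, Theorem 2.5 and Proposition 2.6]. These arcs may be chosen to miss $L$, the marks and any prescribed passages.

Just before a positive event, that event is described by an arc or disc attached to the negative side of the leaf. Just after it, the reverse event is described on the positive side. For negative events the sides are switched.

Suppose that all leaves at a vertex $v$ are $b$-arcs. A saddle then moves their far endpoint along $\mathbf A\setminus v$ in a direction determined by its sign. So *if $v$ takes part in any saddle, it takes part in saddles of both signs.*

### 3.2 Control over the foliation

The next two lemmas extend the change in foliation and the $bb$-exchange move of [BM4, BF] so as to allow marks and passages.

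**Lemma 3.1.** *Suppose that the leaf at $v$ takes part in consecutive events $e_1,e_2$ of the same sign, and is a $b$-arc between them. Then an isotopy, which changes the marked closed braid only by braid isotopy, achieves the following.*

1. *If both events are passages, they merge into one.*
2. *Otherwise, $v$ takes part in only one of the two events, and that one is a saddle.*

*Proof.* Say the sign is positive. Between the events, the $b$-arc divides the page into a negative and a positive half. Reparametrize $\theta$ separately in the two halves, so that everything in the negative half happens first. The reverse of $e_1$ is described in the positive half, and $e_2$ in the negative half. So we may arrange the order to be: the negative half, $e_1$, $e_2$, the positive half.

The two describing arcs or discs are attached to opposite sides of the leaf, so their feet slide freely along it. If both are discs, make the feet coincide. Their union is then a single passage. Otherwise put the foot of a saddle nearer to $v$, and reverse the order of $e_1$ and $e_2$. The other event now takes place away from the leaf at $v$. Each saddle still joins distinct leaves, so no closed leaf appears. ∎

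**Lemma 3.2.** *Let all leaves at $v$ be $b$-arcs. Suppose that, for some sign $\epsilon$, the vertex $v$ takes part in exactly one event of sign $\epsilon$, and that this event is a saddle. Then there is an equivalent braid structure in which $F$ is tiled with two fewer vertices and has the same passages of sign $\epsilon$.*

*Proof.* The other events at $v$ are consecutive and include a saddle. By Lemma 3.1 we reduce them to one saddle. The leaf at $v$ is now $vw_1$ during an interval $I_1$, and $vw_2$ during the complementary interval, with $w_1\ne w_2$.

Let $U_j$ be the half-page cut off by $vw_j$ which does not contain the other vertex $w$. Both saddles are attached from outside $U_j$. During a slight enlargement of $I_1$, the contents of $U_1$ are cut off by an arc just inside $U_1$. During the remaining time, $U_2$ and its leaf are cut off by an arc just outside $U_2$. Perform the interchange.

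Now $v$ and $w_1$ are adjacent on the axis, and $vw_1$ cuts off an empty half-page. Push $F$ across it. This deletes the leaves $vw_1$, and in the other pages joins $w_2v$ to the leaf at $w_1$. Two vertices and two saddles disappear, and no closed leaf is made. ∎

### 3.3 Finiteness for one marked link

**Proposition 3.3.** *A marked link has only finitely many equivalence classes of braid structures of index at most $m$.*

*Proof.* We follow [BM6], using Ito's count [It]. Fix an adapted Seifert surface $F$. Seifert's algorithm, applied in any one braid structure, provides one. In a given equivalence class, of index $n$, tile $F$ with the fewest vertices.

Let $V_\pm$ count the vertices and $h=h_{aa}+h_{ab}+h_{bb}$ the saddles. Then $V_+-V_-=n$ and $V_++V_--h=\chi(F)$. By Lemma 3.2, each negative vertex takes part in at least two saddles of each sign. Hence $h_{ab}+2h_{bb}\ge4V_-$, and
$$2h_{aa}+h_{ab}\le 2n-2\chi(F).$$

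It follows that only boundedly many vertices ever carry an $a$-arc. The $a$-arcs cut a page into a disc, and they change only at $aa$- and $ab$-saddles. At such a saddle the new $a$-arcs can be made disjoint from the old ones, except at endpoints. This leaves finitely many possibilities.

The boundary of a mark meets the $a$-arcs at most $n$ times, which again leaves finitely many possibilities. Its parametrization is determined up to isotopy by a labelling of its arcs of intersection with $F$. Finally, a homeomorphism of a page which fixes the boundary and the $a$-arcs is isotopic to the identity. So these finite data determine the marked closed braid. ∎

### 3.4 Making a disc level

**Proposition 3.4.** *Let $D$ be a coherent disc which misses the marks and meets $L$. Suppose that $\partial D$ is level, in a page containing no mark. Then $D$ is level in an equivalent braid structure.*

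*Proof.* Let $D'$ be the level disc bounded by $\partial D$. Suppose first that the interiors of $D$ and $D'$ are disjoint. Orient the sphere $F=D\cup D'$ by $D$, and tile it so that $D'$ is its only negative passage.

If there are $V$ vertices of each sign, there are $2V-2$ saddles. The number of regions of a page on the positive side of $F$ falls by one at a positive saddle and rises by one at a negative saddle. So exactly $V-1$ saddles are negative.

Suppose $V\ge2$. Each negative vertex takes part in a negative saddle, and each saddle involves two negative vertices. Hence at least two negative vertices take part in exactly one negative saddle. One of them does not take part in the passage $D'$, so Lemma 3.2 applies to it.

We thus reach $V=1$. There are now no saddles, and Lemma 3.1 merges the positive passages into one. This passage is a level subdisc of $D$ containing $D\cap L$. An isotopy shrinking $D$ onto it finishes this case.

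In general, $D$ and $D'$ induce the same framing on their boundary. So we may assume that their interiors meet transversally in circles. Take a circle innermost on $D$, bounding $\Delta\subset D$ and $\Delta'\subset D'$. By linking numbers, $\Delta$ and $\Delta'$ meet $L$ equally often. Thus $D''=(D'\setminus\Delta')\cup\Delta$ is coherent. After a small push, its interior misses $D'$ and meets $D$ in fewer circles. Make $D''$ level by the first case, and use induction. ∎

### 3.5 Full blocks

**Proposition 3.5.** *Let $X_+,X_-$ be the closed braids given by two braid structures on one marked link. If a mark $D$ meets $L$ in $b(X_-)$ points, then exchange moves and destabilizations carry $X_+$ to $X_-$.*

*Proof.* Erase the other marks. In the coordinates of $D$, let $X_-$ be the closure of $\beta$. Inserting $\beta^{-1}$ gives an unlink. The second structure shows that it bounds an adapted union $F$ of discs, each meeting $D$ in one arc. Tile $F$ in the first structure. We simplify it as in [BM5], staying away from $D$.

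Let $V(p,q)$ count the vertices with $p$ families of $a$-arcs and $q$ families of $b$-arcs. On a disc which has a saddle, the Euler characteristic formula [BM5, It] gives
$$2V(1,0)+V(1,1)+2V(0,2)+V(0,3)\ge4 .$$
Vertices of the last two types are removed by Lemma 3.2. If there are none, there are at least two vertices of the first two types. One of them, $v$, has no leaf meeting $D$.

If $v$ has type $(1,1)$ and saddles of equal sign, Lemma 3.1 changes its type to $(1,0)$. In the remaining cases we push $L$ across a neighborhood in $F$ of the leaves at $v$. This reduces the number of vertices. It is a destabilization for type $(1,0)$, and an exchange move with weighted strands, hence an interchange, for type $(1,1)$ [BM, Section 3.3]. These descriptions depend only on the foliated subdisc, which misses $D$. So they remain valid when $\beta$ is put back.

We end with no saddles. The unlink is then the trivial closed braid, and $D$ meets all its strands. Putting back $\beta$ gives $X_-$. ∎

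## 4 Sequences of closed braids

In Sections 4 and 5 all marked links are non-split.

### 4.1 Recording the marks by a link

Thicken each mark to a *box*. The complement of $L$ in a box is a handlebody. By Myers [My], it contains a knot whose exterior is irreducible, boundary-irreducible, atoroidal and anannular. Choose such a knot once for each $k$, and place it in each box with $k$ strands. Also add a *belt*, that is, a parallel copy of the boundary of the mark just outside the box.

Let $E$ be the exterior of $L$ and these added curves, and let $\Phi$ be the part of the boundaries of the boxes lying in $E$. In any braid structure, the boxes and belts can be confined to short angular intervals.

The surface $\Phi$ is incompressible. On the inside this follows from the choice of the knots. On the outside, a compressing disc can be surgered off the annulus joining the box to its belt. Its boundary then lies in one end of the box and has $\lambda=0$, so it is trivial. It follows that $E$ is irreducible.

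**Lemma 4.1.** *Let $W$ be $E$, or a compact irreducible submanifold of $E$ containing a neighborhood of the boxes. Suppose that the complement $W^-$ of the boxes in $W$ is connected. Let $K$ be a circle or a compact connected surface, and let $g:K\times I\to W$ have both ends in $W^-$. Assume that some element of $g_*\pi_1K$ is not conjugate in $\pi_1W$ to a power of a meridian of $L$.*

*If $g$ is an embedding, or an isotopy of knots, then it can be replaced by one in $W^-$ with the same ends.*

*Proof.* Lift $g$ to the cover with group $\pi_1W^-$, starting in the homeomorphic copy of $W^-$. If the lift ended elsewhere, then $g_*\pi_1K$ would fix two edges at a box vertex of the Bass–Serre tree of $\Phi$. The boundary group of a box piece is malnormal, and $\Phi$ is obtained from that boundary by deleting meridional annuli. So every element of $g_*\pi_1K$ would be conjugate to a power of a meridian. Therefore both ends lie in the copy of $W^-$.

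A cover of a Haken manifold with finitely generated group is a compact manifold with part of its boundary removed. This is [Si] combined with the tameness theorem [Ag2, CG]. Each component of the complement of our copy has the same group as the component of $\Phi$ along which it is attached. Its interior is therefore an open collar. Squeeze these collars into $W^-$. ∎

We also note a consequence of the enclosing property of the characteristic submanifold.

**(†)** Let $s$ be a slope on a JSJ torus or a boundary torus of a non-split link exterior with incompressible boundary. If a nontrivial power of $s$ is freely homotopic to a power of a meridian, then $s$ is freely homotopic to that meridian, up to orientation.

### 4.2 Plates and patterns

A *plate* is a compact connected level surface $P\subset E$, in a page missing the boxes and belts. Each of its boundary circles must be either a meridian of $L$ on $\partial E$, or a *rim*, that is, a circle enclosing at least two points of $L$ in the page. We allow *annular* plates, with two rims, and *large* plates, with at least four boundary circles.

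Essential simple curves in a plate have $\lambda\ne0$, so plates are incompressible. A non-peripheral simple curve has smaller $|\lambda|$ than the outer rim.

Let $\mathrm{Mod}(P)$ be the mapping class group fixing the boundary pointwise. Cutting and regluing by one of its elements inserts a pure braid. For a large plate, let $d$ be the distance in the curve graph. This is the Farey graph when there are four boundary circles.

Consider a sequence $(\Lambda_i,\mathbf H_i)$ of marked links with boundedly many marks, with braid structures of index at most $m$. A *pattern* for it consists of:

* one marked link $\Lambda_*$, with a braid structure of index at most $m$ and finitely many plates in distinct pages;
* for each plate $P$, a sequence $f_i=f_i^P\in\mathrm{Mod}(P)$;
* homeomorphisms of marked links from the reglued link $\Lambda_*(f_i)$ to $\Lambda_i$, taking the plates to level surfaces of $\mathbf H_i$.

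The homeomorphisms need not respect the axes.

Some subsequence has a pattern. Indeed, make constant the braid index, the sizes and cyclic order of the marks, and the permutations of the braids between consecutive marks. Then put a plate enclosing all the strands between each two consecutive marks, or a single such plate if there are no marks.

The *complexity* of a pattern is $(n_{m+1},\dots,n_4,n_2)$, ordered lexicographically, where $n_j$ counts the plates with $j$ boundary circles. This is a well-ordering. A pattern is *minimal* if no subsequence has a pattern of smaller complexity. Every sequence has a subsequence with a minimal pattern, and minimality passes to further subsequences.

Fix a nonempty minimal pattern, and use the following notation.

* $E_i$ is the exterior $E$ associated to $\Lambda_i$.
* $C$ is the union of the rims of the large plates and the cores of the annular plates.
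* $M_i$ is $E_i$ with an open tubular neighborhood $n(C)$ removed.
* $N$ is $M_i$ cut along the large plates, and $R\subset\partial N$ is the union of their sides.

The manifold $N$ does not depend on $i$. Both $M_i$ and $N$ are irreducible, because each component of $C$ links $L$. A plate is *parallel* into another if an embedded product in $N$ joins one of its sides, slightly shrunk, to a subsurface of a side of the other.

**Lemma 4.2.**

1. *For an annular plate, $f_i$ is the $t_i$th power of a Dehn twist, with $|t_i|\to\infty$. For a large plate and a fixed curve $c$, we have $d(c,f_ic)\to\infty$.*
2. *No plate is parallel into another plate.*
3. *Call a large plate* fibered *if a product in $N$ joins its two sides. Its monodromy $\psi_i$ satisfies $\min_{c,\ q\ne0}d(c,\psi_i^qc)\to\infty$.*

*Proof.* (1) If $t_i$ is constant on a subsequence, absorb it into $\Lambda_*$ and delete the plate.

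Suppose that $d(c,f_ic)$ is bounded on a subsequence. The group $\mathrm{Mod}(P)$ has finitely many orbits of vertices and edges in the curve graph. So $f_i$ is a product of boundedly many factors, each in a fixed finite set or in the stabilizer of one of finitely many curves. Pass to a subsequence on which the form of this product is constant, and perform the factors in nearby pages. Absorb the constant factors into $\Lambda_*$.

A factor stabilizing a curve is a product of mapping classes of its two complementary surfaces. These have fewer boundary circles than $P$. Use them as plates, replacing any pair of pants by annuli along its rims. The complexity has dropped, a contradiction.

(2) By Lemma 4.1 the product can be moved off the boxes. To check the hypothesis, use a commutator for a large plate. For an annular plate, use (†) in $M_i$ and the fact that its core has $\lambda\ge2$. Now slide the regluing along the product onto the other plate, and delete the first plate. This contradicts minimality.

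(3) Move the product off the boxes. Applying $h\times\mathrm{id}$ to it, with $h\in\mathrm{Mod}(P)$, conjugates $\psi_i$ and gives another pattern of the same complexity. If $d(c_i,\psi_ic_i)$ were bounded on a subsequence, we could in this way make $c_i$ constant, contradicting (1).

The curve graph is Gromov hyperbolic [MM]. So the stable translation length of $\psi_i$ differs from its least displacement by a bounded amount, and (3) follows. ∎

### 4.3 Annuli and tori

We begin with two facts about linking numbers.

**(L1)** Suppose that an incompressible annulus in $M_i$ joins $\partial n(c)$, for a component $c$ of $C$, to another torus of $\partial n(C)$ or to a curve on a large plate. Its far end has linking number zero with $c$, so its near end is the longitude of $c$. By Lemma 4.2(2), applied to the part of the annulus before it first meets a large plate, $c$ is not the core of an annular plate.

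**(L2)** A level curve has framing zero in its page. A simple curve on the boundary of a solid torus in $S^3$ with winding number at least two has nonzero framing on that torus. Hence $N$ contains no Möbius band with boundary in $R$. Also, a Seifert fibered submanifold of $M_i$ having a longitude of $C$ as a fiber on $\partial n(C)$ has no exceptional fibers.

Let $\Sigma$ be the characteristic submanifold of $(N,R)$. Every essential singular annulus with ends in $R$ is homotopic into $\Sigma$. By (L2), the $I$-bundles in $\Sigma$ are products.

If one of them covers a side of a large plate up to collars, then that plate is fibered, by Lemma 4.2(2). Otherwise each side contains a non-peripheral curve which misses the interior of $\Sigma$. Fix one on each side and call it an *anchor*. By Lemma 4.2(1), the distance between the two anchors of a plate, viewed in $M_i$, tends to infinity.

The next argument is of the kind introduced by Hartshorn [Ha].

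**Proposition 4.3.** *For large $i$, the JSJ tori of $M_i$ may be taken independent of $i$, and they have the following properties.*

1. *They meet each large plate only in peripheral curves. The non-annular part of the plate, its* body, *lies in a hyperbolic piece. Each remaining part is a* collar: *a vertical annulus in an adjacent Seifert piece, running to $\partial M_i$.*
2. *The pieces containing no body do not depend on $i$.*
3. *Each other piece $Y_i$ is obtained by regluing a fixed, possibly disconnected, pared manifold $(N_Y,Q)$ along the bodies. Here $Q=N_Y\cap\partial Y_i$.*

*Proof.* Isotope an incompressible torus to meet the large plates minimally. If it meets them, they cut it into essential annuli of $(N,R)$. Suppose that it contains a non-peripheral curve $c$ of a plate. If the plate is not fibered, then $c$ can be made disjoint from each anchor. If it is fibered, then $c$ can be made disjoint from $\psi_ic$. Both are impossible for large $i$.

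A body cannot lie in a Seifert piece. It would be horizontal there, so its plate would be fibered with periodic monodromy. When intersections are minimal, the remaining annuli of the plates are essential in their pieces, and so are vertical in Seifert pieces. Two cannot be consecutive, because adjacent Seifert pieces have different fibers. This proves (1) for one large index $i_0$.

All regluings may be supported in the bodies. So the same tori lie in every $M_i$, and the pieces without bodies do not change. Cutting the hyperbolic piece $Y_{i_0}$ along its bodies gives $(N_Y,Q)$. Every incompressible torus in $N_Y$, and every incompressible annulus with ends in $Q$, is parallel into $Q$. This is because a region of parallelism in $Y_{i_0}$ cannot contain a body.

For large $i$, the first paragraph now shows that every incompressible torus in $Y_i$ is boundary parallel. The piece $Y_i$ is irreducible, and it is not Seifert fibered by the second paragraph. So it is hyperbolic, and our tori are the JSJ tori of $M_i$. ∎

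## 5 Recognizing the curves $C$

### 5.1 Tools from hyperbolic geometry

The *normalized length* of a slope on a Euclidean torus is its length divided by the square root of the area. We use the following results.

**(H1)** [Th, Theorem 0.1, first assertion]; see also [MS]. Let $(N,Q)$ be a pared manifold with $\partial N\setminus Q$ incompressible. It contains an essential $I$-bundle, the *window*, with the following property. For each complementary component $G$, the restrictions to $\pi_1G$ of the discrete faithful representations of $\pi_1N$ which are parabolic on $Q$ are bounded up to conjugacy. We shrink the window slightly, so that $Q$ lies in the components $G$.

**(H2)** Consider discrete faithful representations of $\pi_1P$ which are parabolic on $\partial P$. For $K$ large, the simple curves of length at most $K$ form a nonempty quasiconvex subset of the curve graph, with a constant depending only on $P$ and $K$ [Mi1, Theorem 3.1]. A primitive geodesic shorter than a constant depending only on $P$ is homotopic to a simple curve of $P$ (Thurston; see [Ot]).

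**(H3)** On the boundary of a maximal cusp, every slope has length at least 1. A boundary slope of a $\pi_1$-injective punctured surface $S$ with $\chi(S)<0$ has length at most $6|\chi(S)|$ [Ag1, La].

**(H4)** [HK, BB]; see [Ma] for several cusps. In a sequence of finite-volume hyperbolic manifolds, fill boundedly many cusps along slopes whose normalized lengths tend to infinity. The results are eventually hyperbolic, and the cores are geodesics whose lengths tend to zero. The complement of their Margulis tubes is uniformly bilipschitz to the complement of the filled cusps.

In particular, the shapes of the remaining cusps move a bounded distance. Any other primitive geodesics whose lengths tend to zero come from such geodesics in the unfilled manifolds.

### 5.2 The hyperbolic pieces

The proof of (1) below adapts a counting argument of Futer and Schleimer [FS]. The proof of (3) is in the spirit of Agol and Liu [AL].

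**Proposition 5.1.** *Let $Y_i$ be a piece containing bodies. After passing to a subsequence, the following hold.*

1. *If a body meets a cusp in the slope $p$, then the normalized length of $p$ tends to zero.*
2. *If a cusp meets no body, then either its shape converges in Teichmüller space, or it has a fixed slope of bounded normalized length which is parallel in $N_Y$ to a curve of a body.*
3. *If $\gamma_i$ are primitive closed geodesics whose lengths tend to zero, then for large $i$ a power of $\gamma_i$ is homotopic to a non-peripheral simple curve of a body.*

*Proof of (1).* Suppose not, and let $P$ be the body. By (H3), on a subsequence the maximal cusp torus has bounded area, and hence bounded diameter. Choose a point $y_i$ on it. The injectivity radius at $y_i$ is bounded below. So, for each $K$, the number of homotopy classes of loops at $y_i$ of length at most $K$ is bounded independently of $i$. We will contradict this.

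There are two curves of bounded length in $P$ whose distance tends to infinity. If $P$ is fibered, take any curve of bounded length and its image under $\psi_i$. Otherwise neither side of $P$ lies in the window. Then (H1) gives a fixed non-peripheral curve of bounded length on each side, and Lemma 4.2(1) applies.

Fix $n$. By (H2), near the midpoint of a geodesic between these two curves there are curves $c_1,\dots,c_n$ of bounded length, spaced a large constant distance apart. Only boundedly many non-peripheral simple curves are parabolic, so we may take the $c_j$ loxodromic.

Realize $c_j$ by a pleated surface, and choose a pants decomposition of that surface of bounded length. The pair of pants containing the puncture $p$ has a non-peripheral cuff $e_j$. This cuff is at bounded distance from $c_j$ in the curve graph. It is represented by a loop of bounded length based on the horocycle of length 1 about $p$.

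The image of this base point is not far outside the maximal cusp, because $p$ moves it by at most 1. It is not deep inside the cusp, because of the loop $e_j$. Thus $e_j$ is represented by a loop at $y_i$ of length at most $K$, where $K$ is independent of $i$ and $n$.

The curves $e_j$ are distinct in $P$. A homotopy in $Y_i$ between two of them must therefore begin with an essential annulus in $(N,R)$. If $P$ is not fibered, this makes $e_j$ disjoint from an anchor, although it is far from both. If $P$ is fibered, the two curves differ by a nonzero power of $\psi_i$, contrary to Lemma 4.2(3). So for large $i$ we have $n$ distinct classes of loops. Since $n$ was arbitrary, this is the contradiction.

*Proof of (2).* Let $G$ be the component in (H1) which contains the cusp torus. If $\pi_1G$ is non-abelian, its representations subconverge to a discrete faithful one, and the shapes converge.

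Otherwise $G$ is a thickened torus, and a slope of the cusp is parallel to a curve $c$ of a body. The curve $c$ is non-peripheral, because $(N_Y,Q)$ is pared. Apply (H3) to a component of the body cut along $c$.

*Proof of (3).* Suppose first that, for infinitely many $i$, no nontrivial power of $\gamma_i$ is conjugate into the group of a body. We construct a map $\phi$ from the compact manifold $Y_i$ to the complete hyperbolic manifold, homotopic to the inclusion. By the Margulis lemma, an essential loop of bounded length which meets $\gamma_i$ is a power of $\gamma_i$ when $i$ is large.

On each component $G$, use (H1) to make $\phi$ uniformly Lipschitz and piecewise straight. Since $G$ contains an essential curve of a body, $\phi(G)$ misses $\gamma_i$.

Extend $\phi$ over the horizontal boundary of the window by straight triangles, using a fixed triangulation with no interior vertices. After a small perturbation, these are hyperbolic surfaces of bounded area and bounded boundary length. Each of their points lies on an essential loop of bounded length. So they miss $\gamma_i$ too.

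Regard $Y_i$ as $N_Y$ together with thickened bodies $P\times I$. For each cusp, the set on which a fixed peripheral element has displacement at most a constant is a horoball. It is convex and misses the lifts of $\gamma_i$. So we can extend $\phi$ over $\partial P\times I$ in such a way that $\phi|\partial Y_i$ is homotopic into the cusps without crossing $\gamma_i$. Extend $\phi$ over what remains. It then has degree one at the points of $\gamma_i$.

Let $V$ be a component of the window or a thickened body. The map $\phi|V$ lifts to the cover associated to a body. There every component of the preimage of $\gamma_i$ is a properly embedded line which misses the image of $\partial V$. The local degree is constant along such a line and vanishes far out. So $V$ contributes zero to the degree. The total degree is zero, a contradiction.

Thus some power $\gamma_i^q$ fixes an edge of the Bass–Serre tree of the bodies. If $\gamma_i$ itself fixes an edge, (H2) finishes the proof.

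Otherwise $\gamma_i$ fixes a vertex, and $\gamma_i^q$ fixes distinct edges $e$ and $\gamma_ie$ there. This gives an essential singular annulus in $(N,R)$ whose ends are homotopic in one component of $R$. Homotope it into $\Sigma$. There are no twisted $I$-bundles, so its ends lie in an annulus or in disjoint subsurfaces of $R$. In either case $\gamma_i^q$ is a power of a simple curve. That curve is loxodromic, hence non-peripheral, and it is a power of $\gamma_i$. ∎

### 5.3 Filling in $C$

We now recover $E_i$ from $M_i$. For the core of an annular plate, the filling slope is $\mu\pm t_i\ell$, where $\ell$ is the longitude and $\mu$ is fixed. For a rim it is a fixed slope meeting $\ell$ once.

We may assume that $E_i$ is neither a solid torus nor a thickened torus. Otherwise infinitely many $\Lambda_i$ would be the same unmarked link, and the minimal pattern would be empty.

Each Seifert piece of $M_i$ lies in $S^3$, so it has a planar base of negative orbifold Euler characteristic. By (L1), a Seifert piece $S$ meeting $\partial n(C)$ meets either one core or only rims. There are two cases.

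* *The fiber is not the longitude.* Collars are vertical, so $S$ meets one core. That core becomes an exceptional fiber whose order tends to infinity. The base keeps negative Euler characteristic.
* *The fiber is the longitude.* The curves of $C$ become regular fibers. By (L2) the filled piece is a planar surface times a circle. It can be a solid torus only if it contains at least two components of $C$, which are then rims. Their collars lead into an adjacent hyperbolic piece, and we regard the solid torus as a Dehn filling of that piece.

Every slope along which a hyperbolic piece is filled has normalized length tending to infinity. For rims this follows from Proposition 5.1(1), since the slope meets $p$ once. For cores, the shape of the cusp converges by Proposition 5.1(2) and (L1), while $|t_i|\to\infty$. So (H4) applies.

A *shape* on a torus will now mean a point of its Teichmüller space or of the boundary circle of slopes. Look across a torus in $E_i$, passing through any pieces which have become thickened tori. The shape that we *see* is:

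* the cusp shape, if we reach a hyperbolic piece;
* the fiber slope, if we reach a Seifert piece;
* the meridian, if we reach $\partial E_i$.

**Lemma 5.2.** *Let $S$ be a Seifert piece of $M_i$ which does not become a solid torus, and let $T$ be a torus of $\partial S\setminus\partial n(C)$. On a subsequence, the shapes seen from $S$ across $T$ converge, and one of the following holds.*

* (A) *The limit is not the fiber of $S$.*
* (B) *$T\subset\partial E_i$, and the fiber is the meridian.*
* (C) *The piece across $T$ is hyperbolic, and the fiber is parallel in $M_i$ to a curve of a large plate.*

*Proof.* Use induction on the number of thickened tori passed through. If there are none, the lemma follows from Proposition 5.1, (H4), and the fact that adjacent Seifert pieces have different fibers.

Otherwise let $S'$ be the first thickened torus, and let $T'$ be its far boundary. We claim that the shapes seen across $T$ tend to the fiber of $S'$, which gives (A).

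If $S'$ contains a core, then (B) fails for $(S',T')$ because the core has $\lambda\ge2$, and (C) fails by (L1). So the limit on $T'$ is not the fiber of $S'$. The identification of $T'$ with $T$ is a fixed map composed with $\pm t_i$ twists along that fiber. The claim follows.

If $S'$ contains rims, their collars leave through $T'$, and the identification is fixed. The claim then follows from Proposition 5.1(1). ∎

In particular, Seifert pieces which become adjacent have different fibers. So for large $i$ the JSJ decomposition of $E_i$ consists of the filled pieces, with the solid tori absorbed and the thickened tori discarded.

### 5.4 Thin curves

A *Seifert region* of $E_i$ is a Seifert piece, or a product neighborhood of a JSJ torus or boundary torus with a chosen fibration by circles. Let $S$ be one, with regular fiber $s$, and suppose that $s$ is not seen across any torus $T$ of $\partial S$.

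Choose $h_T\in H_1(T;\mathbb Q)$ with $s\cdot h_T=1$ and with $\sum h_T=0$ in $H_1(S;\mathbb Q)$. Take the linear map $H_1(T;\mathbb R)\to\mathbb C$ which sends $s$ to $1$ and which induces the conformal structure, or kills the slope, seen across $T$. Let $z_T$ be the image of $h_T$, normalized so that $\operatorname{Im}z_T\ge0$. The *weight* of $S$ is
$$w(S)=\Big|\sum_T z_T\Big| .$$

The weight does not depend on the choice of the $h_T$. It is modeled on Minsky's meridian coefficients [Mi2]. For a cusp, $\operatorname{Im}z_T$ is the inverse square of the normalized length of $s$. For a filled piece we may choose the $h_T$ before filling, provided that each filled torus contributes the coordinate of its filling slope.

A sequence of knots $\gamma_i\subset E_i$ is *thin* if, up to isotopy, it consists of one of the following:

* simple closed geodesics in hyperbolic pieces, with lengths tending to zero;
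* exceptional fibers, with orders tending to infinity;
* regular fibers of Seifert regions, with weights tending to infinity.

This definition mentions neither the braid structures nor the pattern. Let $k\ge2$ be the largest value of $|\lambda|$ on the components of $C$.

**Proposition 5.3.** *After passing to subsequences, the following hold.*

1. *Every component of $C$ is thin.*
2. *A thin sequence either is isotopic to a component of $C$ or has $|\lambda|<k$.*

*Proof.* (1) By Section 5.3, we need only treat the components which become regular fibers of a Seifert region.

For a core, case (A) of Lemma 5.2 holds on each unfilled torus, so those coordinates are bounded. The filled torus contributes $\pm t_i$ plus a constant. For a rim, case (B) is impossible, so the weight is defined. On the torus through which its collar leaves, $\operatorname{Im}z_T\to\infty$. In both cases the weight tends to infinity.

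(2) A curve of a plate is isotopic to a component of $C$, or is a meridian, or is non-peripheral. In the last two cases it has $|\lambda|<k$. So the assertion holds for any sequence isotopic to curves of plates.

For geodesics, the assertion follows from (H4) and Proposition 5.1(3). Exceptional fibers outside $C$ have fixed orders.

Consider regular fibers of a Seifert piece. We are done if a component of $C$ is a regular fiber, or if case (C) holds on some torus. Otherwise (A) holds on all unfilled tori. A filling slope, if there is one, tends to a longitude different from the fiber. So the weight is bounded, and the sequence is not thin.

Finally, consider slopes $s=s_i$ on a JSJ torus or boundary torus. This torus corresponds to a chain of $r\ge0$ thickened tori. Their fibers $u_1,\dots,u_r$ are isotopic to components of $C$. Let $\omega,\omega'$ be the shapes seen at the two ends. In the fixed coordinates of its end, each of these shapes

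* is a fixed slope, or
* stays in a compact subset of Teichmüller space, or
* stays in a fixed horoball about a slope parallel to a curve of a plate.

Assume that $s$ is isotopic neither to a component of $C$ nor to a curve of a plate. We may then choose slopes $u_0,u_{r+1}\neq s$, from fixed finite sets, such that $\omega$ equals $u_0$ or lies in a fixed horoball about it, and likewise for $\omega'$ and $u_{r+1}$. Consecutive slopes $u_j,u_{j+1}$ lie on a common torus of $M_i$, so they have bounded intersection number.

Use upper half-plane coordinates with $s$ at infinity. Two finite slopes differ by at most their intersection number. The horoball where a finite slope has normalized length at most $K$ has Euclidean diameter at most $K^2$. Hence the coordinates $z,z'$ of $\omega,\omega'$ are within a bounded distance of each other and of the real axis. The weight $|z-\bar z'|$ is bounded, so the sequence is not thin. ∎

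**Proposition 5.4.** *Let $\gamma$ be a component of $C$ with $|\lambda(\gamma)|=k$. For all large $i$, and for every braid structure of index at most $m$ on $\Lambda_i$, the curve $\gamma$ is isotopic in the complement of $L$ and the marks to a level curve in a page containing no mark.*

*Proof.* Otherwise choose a subsequence and structures $\mathbf H_i'$ for which this fails. Pass to a further subsequence on which $(\Lambda_i,\mathbf H'_i)$ has a minimal pattern. This pattern is nonempty, since otherwise the $\Lambda_i$ would be constant and the first pattern would not be minimal. Let $C'$ and $k'$ be its curves and its largest linking number.

Apply Proposition 5.3(1) to one pattern and Proposition 5.3(2) to the other, in both orders. This gives $k=k'$. It then shows that $\gamma$ is isotopic in $E_i$ to a component of $C'$, which is level for $\mathbf H_i'$.

The curve $\gamma$ is not conjugate to a power of a meridian. For a geodesic this is clear. For a fiber it follows from (†), because the regular fiber has $|\lambda|\ge2$. By Lemma 4.1 the isotopy may be taken to avoid the boxes, a contradiction. ∎

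## 6 The proofs of the theorems

### 6.1 Adding marks

Say that a marked link $\Gamma$ *resolves* $\Lambda$ if both of the following hold:

* $\Lambda$ is obtained from $\Gamma$ by inserting braids at some marks and erasing those marks;
* every braid structure of index at most $m$ on $\Lambda$ is equivalent to one inherited from $\Gamma$.

This relation is transitive.

**Proposition 6.1.** *Let $\Lambda_i$ be non-split marked links with boundedly many marks, each having a braid structure of index at most $m$. Then a single marked link resolves infinitely many of the $\Lambda_i$.*

*Proof.* Choose braid structures, and pass to a subsequence with a minimal pattern. We use induction on its complexity. If the pattern is empty, then $\Lambda_*$ resolves every term.

Otherwise choose a plate $P$ whose outer rim has the largest linking number. Let $D\supset P$ be the level disc which this rim bounds in $\Lambda_*$. It misses the marks and the other plates. Form $\Gamma_i$ from $\Lambda_*$ by making $D$ a new mark and regluing along the plates other than $P$. Then $\Lambda_i$ is obtained from $\Gamma_i$ by inserting $f_i^P$ at $D$ and erasing $D$.

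Let $i$ be large, and take any braid structure of index at most $m$ on $\Lambda_i$. By Proposition 5.4, an isotopy fixing the marks makes $\partial D$ level. By Proposition 3.4, $D$ is level in an equivalent structure. Hence $\Gamma_i$ resolves $\Lambda_i$.

The $\Gamma_i$ are non-split. With the structures inherited from $\Lambda_*$, they have a pattern of smaller complexity. By induction, one marked link resolves infinitely many of them, and therefore infinitely many of the $\Lambda_i$. ∎

### 6.2 Proof of Theorem 2

We first show that finitely many marked links resolve all non-split links of braid index at most $m$. There are countably many marked links up to homeomorphism, say $\Gamma^1,\Gamma^2,\dots$. If no finite set sufficed, we could choose such links $L_i$, with $L_i$ resolved by none of $\Gamma^1,\dots,\Gamma^i$. This contradicts Proposition 6.1.

For each $\Gamma$ in the finite set, choose one braid structure from each equivalence class of index at most $m$. By Proposition 3.3 this gives a finite family of diagrams, and any two of them form a template. If $\Gamma$ resolves $L$, then $L$ is $\Gamma(\beta)$ with its marks erased. Every representative of $L$ with at most $m$ strands is exchange equivalent to $\mathcal D(\beta)$ for some $\mathcal D$ in the family.

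A split link of braid index at most $m$ has a unique decomposition into at most $m$ non-split links. By the split braid theorem [BM4], each representative is exchange equivalent to a side-by-side union of representatives of these. An exchange move on one summand is an exchange move on the union. So it suffices to add the finitely many families made of side-by-side unions of the diagrams already chosen. ∎

### 6.3 Proof of Theorem 1

Let $\mathcal T(m)$ consist of the pairs $(\mathcal D_+,\mathcal D_-)$ in a common family of Theorem 2 such that $b(\mathcal D_+)=m$ and neither diagram has a full block.

By Theorem 2, the braids $X_\pm$ are exchange equivalent to $\mathcal D_\pm(\beta)$ for two diagrams of one family. If there is no full block, conclusion (2) holds. If there is one, then it is full in $\mathcal D_-$, because $b(\mathcal D_-)\le b(\mathcal D_+)$. Proposition 3.5 then gives conclusion (1). ∎

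### 6.4 Proofs of the corollaries

For Corollary 3, let $\nu(m)$ be the size of the largest family in Theorem 2.

For Corollary 4, recall that every transverse link is represented by a closed braid, with self-linking number $e-n$, where $e$ is the exponent sum and $n$ the braid index [Be]. Positive stabilizations and exchange moves preserve the transverse type [BW].

Dynnikov and Prasolov [DP1] proved the following. If $X_1$ and $X_0$ have the same link type, then some closed braid $X$ is obtained from $X_1$ by exchange moves and positive stabilizations and destabilizations, and from $X_0$ by exchange moves and negative ones.

Let $X_1$ represent a given transverse class, with self-linking number $sl$. Let $X_0$ have braid index $b=b(\mathcal X)$ and exponent sum $e_0$. Then $X$ represents the given class and satisfies
$$e-n=sl,\qquad e+n=e_0+b .$$
Thus $n=b+(e_0-b-sl)/2$. Since $n\ge b$, the maximal self-linking number is $e_0-b$, and so $n=b+d$. Distinct transverse classes give distinct exchange classes, and Corollary 3 applies. ∎

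## 7 Open problems

(1) Find an explicit upper bound for $\nu(m)$. Is the exponential growth in Remark 1.2 the true order?

(2) Give an algorithm which lists the families of Theorem 2. For $m=4$, such a list would reduce the comparison of closed 4-braids to questions about exchange moves.

(3) Each template can be realized by Markov moves. Is the number of extra strands needed bounded by a polynomial in $m$?
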